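\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{defi}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{example}[lem]{Example}
\newtheorem*{remark}{Remark}

\title{The Eckmann--Ruelle conjecture for observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dimension of an attractor is computed in practice from the time series of an observable, which need not be generic and need not determine the state. We prove that this dimension exists for every ergodic hyperbolic measure of a $C^\infty$ diffeomorphism and every $C^\infty$ observable. Once enough delays are taken, the pointwise dimension of the image measure and the recurrence rate for the observation exist almost everywhere. They are equal to one constant, given by a formula of Ledrappier--Young type. No mixing is assumed, and only the Lyapunov exponents seen by the observable have to be nonzero. Delays are necessary: for a linear observable on an affine horseshoe, both limits may fail to exist.
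\end{abstract}

\maketitle

\section{Introduction}
The dimension of a strange attractor is rarely measured in the phase space. One records a quantity $f$ along an orbit of the system $(M,T,\mu)$, forms the delay vector
\[f_k(x)=\big(f(x),f(Tx),\dots,f(T^{k-1}x)\big),\]
and counts how often, or how soon, this vector comes back near a former value. The exponent found in this way belongs to the image measure $(f_k)_*\mu$, and the first question is whether it exists.

For a hyperbolic measure $\mu$ itself, the existence of the pointwise dimension is the Eckmann--Ruelle conjecture \cite{ER}. It was proved by Barreira, Pesin and Schmeling \cite{BPS}, after the work of Young \cite{Y} and of Ledrappier and Young \cite{LY}. Barreira and Saussol \cite{BS} conjectured that this dimension is also the recurrence rate. The passage from $\mu$ to its image is usually justified by Takens' theorem \cite{Ta} or by projection theorems \cite{SY,HK,BGS}, which concern typical observables. However, the observable is imposed by the apparatus. A mean field, for instance, may miss a part of the state whatever the number of delays.

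Rousseau and Saussol \cite{RS} considered a prescribed observable. Under super-polynomial mixing, they identified its lower and upper recurrence rates with the lower and upper pointwise dimensions of the image measure, when these are positive. They also proved that the dimension exists for every $C^\infty$ observable when $\mu$ is absolutely continuous. This leaves out the singular measures carried by strange attractors, whose images are known to be less regular: Morris and Sert \cite{MS} and Feng and Xie \cite{FX} found ergodic measures on self-affine sets with a projection whose pointwise dimension is not constant.

We prove here that, with enough delays, the dimension and the recurrence rate exist, coincide and are constant, for every smooth observable of every ergodic hyperbolic measure. We also prove that without delays they may not exist at all.

Section~\ref{statement} contains the statements and the counterexample. We define the entropies of an observation in Section~\ref{information} and linearize the observed dynamics in Section~\ref{linearization}. The dimension is computed in Section~\ref{dimension} and the recurrence rate in Section~\ref{recurrence}.

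\section{Statement of the results}\label{statement}
\subsection{Definitions and general inequalities}
Throughout the paper, $T$ is a $C^\infty$ diffeomorphism of a compact Riemannian manifold $M$ without boundary, $\mu$ is an ergodic invariant probability measure, and $f:M\to\R^N$ is a $C^\infty$ map.

We use the definitions of \cite{RS}. For a measurable map $F$ from $M$ to a Euclidean space, $\underline d^F_\mu(x)$ and $\overline d^F_\mu(x)$ are the lower and upper limits of $\log F_*\mu(B(F(x),r))/\log r$ as $r\to0$. The return times and the (non-instantaneous) recurrence rates are
\[\tau^F_{r,p}(x)=\inf\{m>p:\ |F(T^mx)-F(x)|<r\},\]
\[\underline R^F(x)=\lim_{p\to\infty}\liminf_{r\to0}\frac{\log\tau^F_{r,p}(x)}{-\log r},\qquad
\overline R^F(x)=\lim_{p\to\infty}\limsup_{r\to0}\frac{\log\tau^F_{r,p}(x)}{-\log r}.\]
We omit the bars when the lower and upper values agree. By \cite[Theorem 2]{RS}, for every such $F$,
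\begin{equation}\label{RSineq}
\underline R^F\le\underline d^F_\mu\qquad\text{and}\qquad\overline R^F\le\overline d^F_\mu\qquad\text{almost everywhere.}
\end{equation}

The next space is borrowed from control theory \cite{HeK}.
\begin{defi}
The unobservable space at $x$ is
\[K_x=\bigcap_{m\in\Z}\ker d_x(f\circ T^m).\]
The observed exponents are the Lyapunov exponents of the cocycle induced by $dT$ on $TM/K$. We denote by $\kappa\ge0$ the multiplicity of $0$ as an observed exponent, and by $k(x)$ the least $k\geq 1$ such that $\ker d_xf_k=K_x$.
\end{defi}
The observed exponents are among the exponents of $\mu$. The number $k(x)$ is finite almost everywhere. Indeed, $K^+_x=\bigcap_k\ker d_xf_k$ satisfies $d_xT(K^+_x)\subset K^+_{Tx}$. Since $\mu$ is invariant, the two sides have the same dimension almost everywhere. Thus $K^+$ is invariant in both time directions, and $K^+=K$.

\begin{theorem}\label{thgen}
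There are numbers $h_\chi\ge0$, indexed by the nonzero observed exponents, with $\sum_{\chi>0}h_\chi\le h_\mu(T)$ and $\sum_{\chi<0}h_\chi\le h_\mu(T)$, such that
\begin{equation}\label{LYformula}
D=\sum_{\chi\neq0}\frac{h_\chi}{|\chi|}
\end{equation}
satisfies, for $\mu$-almost every $x$ and every $k\ge k(x)$,
\[D\le\underline R^{f_k}(x)\le\underline d^{f_k}_\mu(x)\qquad\text{and}\qquad\overline R^{f_k}(x)\le\overline d^{f_k}_\mu(x)\le D+\kappa.\]
\end{theorem}
The $h_\chi$ are differences of conditional entropies, defined in Section~\ref{entropies}. Bounds of this kind for the dimension of $\mu$ itself are due to Ledrappier and Young \cite{LY} (from above) and to Ben Ovadia and Rodriguez Hertz \cite{BR} (from below).

\subsection{Exact dimension for observations}
The case $\kappa=0$ of Theorem~\ref{thgen} is our main theorem.
\begin{theorem}\label{thmain}
Suppose that $\mu$ is hyperbolic, or only that no observed exponent is zero. Then
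\[R^{f_k}(x)=d^{f_k}_\mu(x)=D\]
for $\mu$-almost every $x$ and every $k\ge k(x)$.
\end{theorem}
When $f$ is an embedding, this gives a new proof of the Eckmann--Ruelle conjecture and proves the conjecture of Barreira and Saussol, both in the class $C^\infty$. If $\ker df$ is invariant almost everywhere, the theorem applies to $f$ itself.

When $K\ne0$, the delay vector need not determine its successor or its predecessor, so there is no diffeomorphism to which \cite{BPS} could be applied. The closest earlier results concern other measures with overlaps: those of conformal and affine iterated function systems \cite{FH,Fe}, and the contracting or hyperbolic stationary measures of Brown and Rodriguez Hertz \cite{BRH} and Brown and Lee \cite{BL}. In these works a family of maps acts on the space which carries the measure. Here no such family is given, and $\ker df_k$ need not have constant rank near the typical points of $\mu$.

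\begin{corollary}
If $M$, $T$ and $f$ are real analytic, there is $k_0$ such that, for every $k\ge k_0$ and every ergodic hyperbolic measure $\mu$, the measure $(f_k)_*\mu$ is exact dimensional and $R^{f_k}=\dim_H(f_k)_*\mu$ almost everywhere.
\end{corollary}
\begin{proof}
A decreasing sequence of zero sets of analytic maps is stationary on compact sets \cite{Fr}. Applied to $df_k:TM\to\R^{Nk}$ and to the unit tangent bundle, this gives $k_0$ with $\ker df_{k_0}=K^+$ everywhere. So $k(x)\le k_0$ almost everywhere, for every $\mu$. An almost everywhere constant pointwise dimension equals the Hausdorff dimension \cite{Y}.
\end{proof}

A sampled flow has a zero exponent, but the dimension still exists.
\begin{theorem}\label{thflow}
Suppose that $T$ is the time-one map of a $C^\infty$ flow which preserves $\mu$, and that the Oseledets space of the exponent $0$ is the direction of the flow. Then $d^{f_k}_\mu(x)=D+\kappa$ for $\mu$-almost every $x$ and every $k\ge k(x)$.
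\end{theorem}

The proof also shows that, for smooth data, hyperbolicity can replace the mixing assumption of \cite{RS}.
\begin{prop}\label{proprec}
If $\kappa=0$, then $\underline R^f=\underline d^f_\mu$ and $\overline R^f=\overline d^f_\mu$ almost everywhere on $\{\underline d^f_\mu>0\}$.
\end{prop}

Some assumption on zero exponents is needed in Theorem~\ref{thmain}, already for embeddings \cite{LM}. No finite smoothness of $f$ is sufficient either.
\begin{example}
Take an affine horseshoe with unstable coordinate $\sum_{t\ge0}2\xi_t3^{-t-1}$, where the $\xi_t$ are independent fair bits. Let $r\ge1$, $S=\bigcup_i[4^i,2\cdot4^i)\cap\Z$ and $f=\sum_{t\in S}\xi_t3^{-(r+1)t}$. Since $|f(x)-f(y)|\le Cd(x,y)^{r+1}$, Whitney's theorem extends $f$ to a $C^r$ function. Fixing $f_k$ up to $3^{-(r+1)n}$ amounts to fixing $\#(S\cap[0,n))+O(k\log n)$ bits. As $S$ has no density, $\underline d^{f_k}_\mu<\overline d^{f_k}_\mu$ almost everywhere, for every $k$.
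\end{example}

\subsection{On the necessity of the delays}
\begin{theorem}\label{thcounter}
There are a $C^\infty$ diffeomorphism of the three-sphere with an affine horseshoe, an ergodic measure $\mu$ on this horseshoe, and a $C^\infty$ function $f$ which is linear near it, such that
\[0<\underline R^f=\underline d^f_\mu<0.6\qquad\text{and}\qquad\overline R^f=\overline d^f_\mu>0.9\]
on a set of measure at least $0.99$.
\end{theorem}
The function will be the sum of two unstable coordinates, each of which has random digits at half of the scales. We arrange that these two sets of scales are alternately almost equal and almost disjoint.

\begin{lem}\label{lemclock}
Let $\delta>0$. There are integers $n_i\to\infty$ and an ergodic stationary process $(\alpha_t,c_t)_{t\in\Z}$ in $\{\pm1\}\times\{0,\pm\frac12\}$, with $c_0$ of mean zero, such that the following holds with probability at least $1-\delta$. For every $i\geq1$, all but $3\delta n_i$ of the integers $t\in[0,n_i)$ satisfy
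\[c_t=0,\qquad S_t:=c_0+\dots+c_{t-1}\in\Z,\qquad\alpha_{t+S_t}=(-1)^i\alpha_t.\]
\end{lem}
\begin{proof}
Let $z$ be a Haar distributed $2$-adic integer. Choose powers of two $m_j$ with $\sum1/m_j<\delta$. Cut the positions $0,1,2,\dots$ of the binary digits into consecutive levels $j\ge1$. The level $j$ consists of $m_j$ marked positions, each followed by a gap, and then of $\log_2m_j$ address positions. The address digits of $z$ select one marked position $p_j(z)$ of this level. Let $a_j(z)$ be the digit of $z$ at $p_j(z)$. Let $\log_2n_j$ be the number of positions in the first $j$ levels, so that $n_0=1$. We take the gaps so long that, with probability at least $1-\delta$, every gap contains both a $0$ and a $1$.

The function $2^{p_j}$ depends on $z$ modulo $n_j$ and is constant on runs of $n_j/m_j$ consecutive residues. Interpolating at the beginning of each run, we obtain $s_j:\Z/n_j\Z\to\frac12\Z$ whose increment $s_j(z+1)-s_j(z)$ lies in $\{0,\pm\frac12\}$ and vanishes unless $z\equiv2^{j-1}$ modulo $2^j$. The duration of the interpolation does not depend on the last gap of the level. If this gap is long enough, we therefore have
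\[s_j(z)=s_j(z+1)=2^{p_j(z)}\]
outside a set $Y_j$ of measure at most $\delta2^{-j}/n_{j-1}$. With an independent fair sign $\alpha_0$, put
\[c_t=\sum_j\big(s_j(z+t+1)-s_j(z+t)\big),\qquad\alpha_t=\alpha_0\prod_j(-1)^{a_j(z+t)-a_j(z)}.\]
The sum has at most one nonzero term, and the product is finite when $z\notin\Z$. The process is stationary and $c_0$ has mean zero. We pass to an ergodic component of $(z,\alpha_0)\mapsto(z+1,\alpha_1)$. By unique ergodicity, $z$ remains Haar distributed.

With probability at least $1-\delta$, we have $z+t\notin Y_j$ for all $j$ and all $0\le t<n_{j-1}$. Fix such a $z$, and let $w=z+t$ with $0\le t<n_i$. The levels $j>i$ contribute neither to $S_t$ nor to $c_t$. As $t$ varies, $w$ is equidistributed modulo $n_i$. So, except for $3\delta n_i$ values of $t$, in every level $j\le i$ we have $w\notin Y_j$ and $p_j(w)\ne p_j(z)$, and each gap of $w$ contains both digits. Then $c_t=0$ and
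\[S_t=\sum_{j\le i}\big(2^{p_j(w)}-2^{p_j(z)}\big).\]
When $S_t$ is added to $w$, the carries and borrows stop in the gaps. The addresses are unchanged, and $a_j$ changes exactly for $j\le i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thcounter}]
We use the elementary rules (a), (b) and (e) of Section~\ref{rules}. Apply Lemma~\ref{lemclock} with $\delta=0.01$. Let $B$ be a large integer and $\beta=100B$. Given the process, choose independent digits $\xi_t,\eta_t\in\{0,\dots,B-1\}$: $\xi_t$ is uniform if $\alpha_t=1$, $\eta_t$ is uniform if $\alpha_t=1$ and $c_t=0$, and they are zero otherwise. The process $(\alpha_t,c_t,\xi_t,\eta_t)$ is a factor of the product of an ergodic system with a Bernoulli shift, hence it is ergodic.

Number the six pairs $(\alpha,c)$ by $e\in\{0,\dots,5\}$. To each possible letter $(\alpha,c,\xi,\eta)$ associate the contraction
\[(x_1,x_2)\mapsto\big((12\xi+2e+x_1)/\beta,\ 2\eta/\beta+\beta^{-1-c}x_2\big).\]
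The images of $[0,1]^2$ are disjoint subrectangles, because $\eta=0$ when $c\ne0$. Their inverses, together with contractions of a third coordinate onto disjoint intervals, define an affine horseshoe. Its branches preserve orientation and map disjoint boxes to disjoint boxes, so they extend to a diffeomorphism of the sphere. Let $\mu$ be the measure coded by the process, and let $f=x_1+x_2$ near the horseshoe. Then
\[f=\sum_{t\ge0}(12\xi_t+2e_t)\beta^{-t-1}+\sum_{t\ge0}2\eta_t\beta^{-t-S_t-1}.\]

Let $U=\{t\ge0:\alpha_t=1\}$, $U'=\{t+S_t:t\in U,\ c_t=0\}$ and $U_n=(U\cup U')\cap[0,n)$. The map $t\mapsto t+S_t$ is strictly increasing. By the ergodic theorem, $S_t=o(t)$ and $U$ has a density. On the event of Lemma~\ref{lemclock}, the odd values of $i$ show that this density is within $3\delta/2$ of $1/2$. It follows that, for $n=n_i$ large, $U_n$ has at most $0.55n$ elements if $i$ is even, and contains at least $0.93n$ integers if $i$ is odd.

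Once $(\alpha_t,c_t)_{0\le t<2n}$ is known, $f$ is within $O(\beta^{-n})$ of a known number plus $\sum_{m\in U_n}w_m\beta^{-m-1}$, with integers $0\le w_m<\beta$. So the image of $\{\#U_n\le0.55n\}$ is covered by $O(6^{2n}\beta^{0.55n})$ intervals of length $\beta^{-n}$. By (b) and (e), $\underline d^f_\mu\le0.55+2\log6/\log\beta$ on our event.

Next, select one uniform digit at each integer scale $m\in U_n$, and condition on all the other digits and on the whole process $(\alpha_t,c_t)$. Then $f$ is a constant plus $\sum w_m\beta^{-m-1}$, where the $w_m$ are independent, each uniform on $B$ even integers of $[0,\beta/2)$. Distinct choices give values at least $\beta^{-n}$ apart. So an interval of length $\beta^{-n}$ has conditional probability $O(B^{-\#(U_n\cap\Z)})$. By (a) and (e), $\overline d^f_\mu\ge0.93\log B/\log\beta$ and $\underline d^f_\mu>0$ on our event. We take $B$ large and apply Proposition~\ref{proprec}.
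\end{proof}

\begin{remark}
We do not know whether such an example exists on a surface, or for a Gibbs measure.
\end{remark}

\section{Information and observed entropies}\label{information}
\subsection{An adapted partition}
A measurable function $L\ge1$ is \emph{tempered} if $\log L(T^nx)=o(|n|)$ almost everywhere. We use the following standard consequence of the Oseledets theorem (see \cite{BP}). Let $A$ be a finite dimensional measurable linear cocycle over $T$, with $A$ and $A^{-1}$ bounded. Suppose that $\theta$ is not an exponent of $A$, and let $\Pi^<$, $\Pi^>$ be the Oseledets projections for the exponents below and above $\theta$. Then there is a tempered $L$ with
\begin{equation}\label{dichotomy}
\|A_x^m\Pi_x^<\|\le L(x)e^{\theta m},\qquad\|A_x^{-m}\Pi_x^>\|\le L(x)e^{-\theta m}\qquad(m\ge0).
\end{equation}

For a partition $\cP$, we write $\cP(x)$ for the atom of $x$, $\cP_j=T^{-j}\cP$, and $\cP_I=\bigvee_{j\in I\cap\Z}\cP_j$. Partitions are identified with the $\sigma$-algebras they generate. The construction below is Ma\~n\'e's \cite{Ma}.

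\begin{lem}\label{lempart}
There are $\sigma>0$ and a countable partition $\cP$ of finite entropy with the following property, for $T$ and for $T^{-1}$. Let $\eps,t>0$. For almost every $x$ and all large $n$, if $0\le j\le tn$, $y\in\cP_{[0,j]}(x)$ and $d(x,y)\le e^{-2\eps n}$, then
\[d(T^mx,T^my)\le\max\big(e^{-\eps n},e^{-\sigma(j-m)}\big)\qquad(0\le m\le j).\]
\end{lem}
\begin{proof}
The property passes to refinements, so it suffices to treat $T$. Choose $\sigma$ so that $dT$ has no exponent in $(0,3\sigma]$. Write $v=v^{cs}+v^u$ according to the nonpositive and the positive exponents, and set
\[\|v\|=\max\Big(\sup_{m\ge0}e^{-\sigma m}|dT^mv^{cs}|,\ \sup_{m\ge0}e^{3\sigma m}|dT^{-m}v^u|\Big).\]
Then $|v|/2\le\|v\|\le L(x)|v|$ with $L$ tempered. Also $\|dTv^{cs}\|\le e^\sigma\|v^{cs}\|$ and $\|dTv^u\|\ge e^{3\sigma}\|v^u\|$.

The vectors $v_m=\exp_{T^mx}^{-1}(T^my)$ satisfy $|v_{m+1}-dTv_m|\le C|v_m|^2$. Let $\rho=c/(L\cdot L\circ T)$ with $c\leq 1/2$. If $|v_m|\le\rho(T^mx)$, then $\|v_m\|\le1/2$ and $\|v_{m+1}-dTv_m\|\le2Cc\|v_m\|$. For $c$ small, this gives
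\begin{equation}\label{cone}
\|v^u_m\|\ge\|v_m^{cs}\|\quad\Longrightarrow\quad\|v^u_{m+1}\|\ge e^{2\sigma}\|v_m\|\ge\|v_{m+1}^{cs}\|.
\end{equation}

Choose $c'>0$ so that $\Lambda=\{x:\rho(T^mx)\ge c'e^{-m}\text{ for all }m\ge0\}$ has positive measure. Let $C_1\geq1$ be a Lipschitz constant of $T$. Cut the part of $\Lambda$ with first return time $l$ into $e^{O(l)}$ sets of diameter at most $c'(eC_1)^{-l}$, and cut $M\setminus\Lambda$ into finitely many sets. We take all diameters much smaller than the injectivity radius. The return time is integrable, so this partition $\cP$ has finite entropy.

Let $y$ be as in the statement. Then $|v_m|\le\rho(T^mx)$ for $0\le m\le j$. From the first visit of $x$ to $\Lambda$ on, this is seen by going back to the latest visit. Before the first visit, it holds because $n$ is large. If $v_m$ is in the cone $\|v^u\|\ge\|v^{cs}\|$, then \eqref{cone} gives $|v_m|\le2e^{-2\sigma(j-m)}\|v_j\|\le e^{-\sigma(j-m)}$.

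The other times $m$ form an initial interval, on which $|v_m|\le2L(T^mx)|v^{cs}_m|$. By \eqref{dichotomy} with $\theta>0$ arbitrarily small, the maps $v\mapsto dT^{m-l}v^{cs}$ at $T^lx$ have norm $e^{o(n)}$, uniformly for $0\le l\le m\le tn$. On this interval we thus have
\[|v_m|\le e^{o(n)}\big(|v_0|+\max_{l<m}|v_l|^2\big),\]
and $|v_m|\le e^{-\eps n}$ follows by induction.
\end{proof}
We fix $\cP$ and $\sigma$, and put $h=H(\cP_1|\cP_{\le0})=H(\cP_{-1}|\cP_{\ge0})\le h_\mu(T)$.

\subsection{The observed entropies}\label{entropies}
For $t\ge0$, let $\cD_t$ be the partition of $\R^N$ into dyadic cubes with side in $[e^{-t},2e^{-t})$. We translate all these grids by one vector. For a uniformly random vector of $[0,1]^N$, a given point lies within $m^{-2}2^{-m}$ of the faces of the grid of side $2^{-m}$ with probability $O(m^{-2})$. By Fubini's theorem, we can fix the vector so that the $f_*\mu$-measures of these neighborhoods are summable in $m$. The Borel--Cantelli lemma then gives, for $0<\lambda<\theta$,
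\begin{equation}\label{grid}
e^{\theta i}\dist\big(f(T^{\pm i}x),\partial\cD_{\lambda i}\big)\xrightarrow[i\to\infty]{}\infty\qquad\text{almost everywhere.}
\end{equation}

For $\lambda>0$ and $J\ge1$, define
\[\cG^+_{\lambda,J}=\cP_{\le0}\vee\bigvee_{i\ge J}(f\circ T^{-i})^{-1}\cD_{\lambda i},\qquad h^+(\lambda)=\sup_JH(\cP_1|\cG^+_{\lambda,J}).\]
This is the uncertainty on the next symbol when the past symbols are known and the reading made $i$ steps ago is known up to $e^{-\lambda i}$. Replacing $T$ by $T^{-1}$ defines $\cG^-_{\lambda,J}$ and $h^-$. The functions $h^\pm$ are nonincreasing, with values in $[0,h]$. Since the grids are nested, $\cG^+_{\lambda,J}\subset T^{-1}\cG^+_{\lambda,J}$.

\begin{defi}
For an observed exponent $\chi>0$, $h_\chi$ is the size of the jump of $h^+$ at $\chi$. For $\chi<0$, it is the size of the jump of $h^-$ at $|\chi|$.
\end{defi}
From now on $k\geq1$ is fixed, and
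\[F=f_k,\qquad X_k=\{x:k(x)\le k\},\qquad Z_n=\bigvee_{0\le m<k}(f\circ T^m)^{-1}\cD_n.\]
Thus $Z_n$ records the cube of $\R^{Nk}$, of side about $e^{-n}$, which contains $F(x)$.

\subsection{Pointwise information inequalities}\label{rules}
For a countable partition $\xi$ and a $\sigma$-algebra $\cF$, let $I(\xi|\cF)(x)=-\log\mu(\xi(x)|\cF)(x)$. Recall the chain rule $I(\xi\vee\eta|\cF)=I(\eta|\cF)+I(\xi|\eta\vee\cF)$. We write $u_n\lesssim v_n$ if $\limsup(u_n-v_n)/n\le0$ almost everywhere, and $u_n\approx v_n$ if this holds in both directions. The following likelihood ratio bound is classical in information theory; compare \cite{AC}.

\begin{lem}\label{lempred}
For each $n$, let there be given $\sigma$-algebras $\cF_0\subset\dots\subset\cF_m$, countable partitions $\xi_j\subset\cF_{j+1}$, and $\cF_j$-measurable functions $q_j(P,\cdot)\ge0$, $P\in\xi_j$, with $\sum_Pq_j(P,\cdot)\le1$. Then, for almost every $x$ and all large $n$,
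\[\sum_{j<m}I(\xi_j|\cF_j)(x)\le-\sum_{j<m}\log q_j(\xi_j(x),x)+2\log n.\]
\end{lem}
\begin{proof}
The ratio $q_j(\xi_j(x),x)/\mu(\xi_j(x)|\cF_j)(x)$ is $\cF_{j+1}$-measurable and has conditional expectation at most $1$ given $\cF_j$. The product of these ratios thus has integral at most $1$. By the Borel--Cantelli lemma it is eventually at most $n^2$.
\end{proof}
We call the $q_j$ \emph{predictors}. The lemma has the following consequences.
\begin{enumerate}[(a)]
\item If $\cF_n\subset\cF'_n$, then $I(\xi_n|\cF'_n)\lesssim I(\xi_n|\cF_n)$. Use the predictor $\mu(\cdot|\cF_n)$.
\item Let $\mathcal L_n(x)$ be a finite list of atoms of $\xi_n$ depending $\cF_n$-measurably on $x$. Then $I(\xi_n|\cF_n)(x)\le\log\#\mathcal L_n(x)+2\log n$ for almost every $x$ and all large $n$ such that $\xi_n(x)\in\mathcal L_n(x)$. Use the uniform predictor.
\item If $\cP\subset\cG\subset T^{-1}\cG$, $s<t$ and $\cF_n\subset T^{-\lfloor sn\rfloor}\cG$, then
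\[I(\cP_{(sn,tn]}|\cF_n)\gtrsim(t-s)n\,H(\cP_1|\cG).\]
Use the filtration $T^{-j}\cG$, the predictors $\mu(\cdot|\cF_n\vee\cP_{(sn,j]})$ for $\cP_{j+1}$, and Birkhoff's theorem.
\item $I(\cP_{(sn,tn]})\approx(t-s)nh$ (the Shannon--McMillan--Breiman theorem). The lower bound is (c). For the upper bound, predict each symbol from the $J$ previous ones and let $J\to\infty$.
\item Almost everywhere, $\underline d^F_\mu=\liminf I(Z_n)/n$ and $\overline d^F_\mu=\limsup I(Z_n)/n$. Indeed, the cube $P$ of $F(x)$ lies in $B(F(x),Ce^{-n})$, and its triple $3P$ contains $B(F(x),e^{-n})$. Use the predictor $3^{-Nk}F_*\mu(3P)$.
\end{enumerate}

\section{Linearization of the observed dynamics}\label{linearization}
\subsection{Smooth maps with nested kernels}
On $X_k$, the differential of $F$ determines that of every $f\circ T^m$. The next lemma turns this into an estimate between points. It plays the role of the Sard-type argument in \cite{RS}, and holds for any finite Borel measure.

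\begin{lem}\label{lemflat}
Let $F$ and $G$ be $C^\infty$ maps from $M$ to Euclidean spaces, and let $Y$ be a Borel set on which $\ker dF\subset\ker dG$. Up to a null set, $Y$ is a countable union of compact sets $E$ with the following property. For every $r$ there is $C$ such that, for all $x,y\in E$, some $z\in M$ satisfies
\[d(x,z)\le C|F(y)-F(x)|,\qquad|G(y)-G(z)|\le Cd(x,y)^{r+1}.\]
\end{lem}
\begin{proof}
By exhaustion, it suffices to find one such $E$ of positive measure when $\mu(Y)>0$. Let $\Sigma$ be an embedded $C^\infty$ submanifold of least dimension with $\mu(Y\cap\Sigma)>0$, and let $\nu$ be the restriction of $\mu$ to $Y\cap\Sigma$. If $\dim\Sigma=0$, take a point for $E$.

Otherwise, let $\psi$ be a smooth function in a chart of $\Sigma$. The set $\{\psi=0,\ d\psi\ne0\}$ is a submanifold of smaller dimension, so it is $\nu$-null. Applying this to all the partial derivatives of $\psi$, we see that $\psi$ vanishes to infinite order at $\nu$-almost every one of its zeros.

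Choose $a$ such that $d(F|_\Sigma)$ has rank $a$ on a set of positive $\nu$-measure. A subset $Y'\subset Y$ of these points, of positive measure, lies in a closed box of a chart $(u,v)$ of $\Sigma$, where $u$ consists of $a$ components of $F$. On $Y'$ we have $\partial_vF=0$, hence $\partial_vG=0$. So $\partial_vG$ vanishes to infinite order on a compact set $E\subset Y'$ of positive measure. For $x=(u,v)$ and $y=(u',v')$ in $E$, take $z=(u',v)$. The first estimate follows from $|u'-u|\le|F(y)-F(x)|$. The second follows from Taylor's formula for $\partial_vG$ at $x$, by integration from $z$ to $y$.
\end{proof}

\subsection{The cocycle on jets}
As in the theory of normal forms (e.g.\ \cite{Me}), we make the dynamics linear by letting it act on jets. Fix $\eps>0$ and an integer $r\ge2/\eps$. For a smooth function $\phi$, let $j_x\phi$ be the Taylor polynomial of degree $r$ of $\phi\circ\exp_x-\phi(x)$ at $0$. Polynomials on $T_xM$ are given the $L^2$ norm of the unit ball. Let $V_x$ be the span of the $j_x\phi$, where $\phi$ runs over the components of all the $f\circ T^m$, $m\in\Z$.

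The map $j_{Tx}\phi\mapsto j_x(\phi\circ T)$ is a linear isomorphism from $V_{Tx}$ onto $V_x$. Its transpose $A_x:V_x^*\to V^*_{Tx}$ is a measurable cocycle, with $A$ and $A^{-1}$ bounded. For $y$ near $x$ and $w\in T_xM$, define $\delta_x(y),\iota_xw\in V_x^*$ by
\[\delta_x(y)(p)=p(\exp_x^{-1}y),\qquad(\iota_xw)(p)=d_0p(w).\]
Taylor's formula gives, with uniform constants,
\begin{align}
\delta_{Tx}(Ty)&=A_x\delta_x(y)+O(d(x,y)^{r+1}),\label{linear}\\
\phi(y)-\phi(x)&=\delta_x(y)(j_x\phi)+O(d(x,y)^{r+1})\label{taylor}
\end{align}
for each fixed $\phi$ as above. The map $\iota$ is bounded, has kernel $K$, and satisfies $A\iota=\iota\,dT$. So it sends each Oseledets space of $dT$ into the Oseledets space of $A$ with the same exponent, and it vanishes on those whose exponent is not observed.

We write $O_x$ when the constant may depend on $x$.
\begin{lem}\label{lemfirst}
Up to a null set, $X_k$ is a countable union of sets $E$, called regular, such that for $x\in E$ and $y\in E$ close enough to $x$ there is $w\in T_xM$ with
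\[|w|=O_x(|F(y)-F(x)|),\qquad\delta_x(y)=\iota_xw+O_x\big(|w|^2+d(x,y)^{r+1}\big).\]
\end{lem}
\begin{proof}
Split $X_k$ according to the least $l$ such that the jets of the components of $G=(f\circ T^m)_{|m|\le l}$ span $V_x$. Apply Lemma~\ref{lemflat} to each part. Since $d(x,z)=O(d(x,y))$, formula \eqref{taylor} for these components gives $\delta_x(y)-\delta_x(z)=O_x(d(x,y)^{r+1})$. Take $w=\exp_x^{-1}z$.
\end{proof}

\subsection{Propagation of the precision}
Let $x,y,j,n$ be as in Lemma~\ref{lempart}. Put $\Delta_m=\delta_{T^mx}(T^my)$ and $e_m=\Delta_m-A\Delta_{m-1}$. The $\Delta_m$, $0\le m\le j$, are uniformly bounded, and \eqref{linear} gives
\begin{equation}\label{errors}
|e_m|\le C\big(e^{-2n}+e^{-\sigma r(j-m)}\big).
\end{equation}
Suppose that $\theta$ is not an exponent of $A$. We solve the recursion forward for $\Pi^<$ and backward for $\Pi^>$. By \eqref{dichotomy},
\begin{align}
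|\Pi^<\Delta_m|&\le|A^m\Pi^<\Delta_0|+\sum_{0<l\le m}L(T^lx)e^{\theta(m-l)}|e_l|,\label{slow}\\
|\Pi^>\Delta_m|&\le CL(T^jx)e^{\theta(m-j)}+\sum_{m<l\le j}L(T^lx)e^{\theta(m-l)}|e_l|.\label{fast}
\end{align}

Given $t>0$, call $\lambda$ \emph{admissible} if $0<\lambda<2/t$ and no observed exponent $\chi$ satisfies $1/t\le\chi\le\lambda$. In particular every positive $\lambda<1/t$ is admissible. Let $\cB_n$ be a partition of $M$ into $O(e^{2\eps n\dim M})$ sets of diameter at most $e^{-2\eps n}$.

\begin{lem}\label{lemprop}
Let $\lambda$ be admissible for $t$, and suppose $\sigma r>2/t$. There are $\theta>\lambda$ and an almost everywhere finite measurable function $\Gamma\ge1$ with the following property. Let $E$ be regular. For almost every $x\in E$ and all large $n$, if $0\le i\le j\le tn$ and $y\in E\cap(\cP_{[0,j]}\vee Z_n\vee\cB_n)(x)$, then
\[|f(T^{j-i}y)-f(T^{j-i}x)|\le\Gamma(T^jx)e^{-\theta i}+1/n.\]
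\end{lem}
\begin{proof}
Choose an admissible $\theta>\lambda$ which is not an exponent of $A$. Choose $\theta_1\in(0,1/t)$ larger than every observed exponent below $\theta$. By Lemma~\ref{lemfirst}, $\Delta_0=\iota w+O_x(e^{-2n})$ with $|w|=O_x(e^{-n})$. Only observed exponents occur in $\iota w$, so for $m\le tn$
\[|A^m\Pi^<\Delta_0|=O_x\big(e^{(\theta_1t-1)n}+e^{(\theta t-2)n}\big).\]
This is exponentially small. So is the contribution of the term $e^{-2n}$ of \eqref{errors} to \eqref{slow} and \eqref{fast}, which is at most $e^{(\theta t-2)n+o(n)}$. For $m=j-i$, the remaining terms add up to at most
\[Ce^{-\theta i}\sum_{l\ge0}L(T^{j-l}x)e^{(\theta-\sigma r)l},\]
where $C$ does not depend on $x$. The series is a function of $T^jx$, and it converges because $L$ is tempered and $\theta<\sigma r$. We conclude by \eqref{taylor} for the components of $f$, where the error is $O(e^{-2n}+e^{-\sigma ri})$.
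\end{proof}

The space $V_x$ and the regular sets do not depend on the direction of time, so this subsection applies equally to $T^{-1}$, with the same $F$ and $Z_n$.

\section{Existence of the pointwise dimension}\label{dimension}
\subsection{The information shared with the itinerary}
The next proposition says that, once $Z_n$ is known, the symbol at time $j>0$ carries the information $h^+(n/j)$.

\begin{prop}\label{propblock}
Let $0<s<t$, let $\lambda_1>1/s$, and let $\lambda$ be admissible for $t$. If $\cP_{[0,sn]}\subset\cF_n\subset\cP_{\le sn}$, then on $X_k$
\[(t-s)n\,h^+(\lambda_1)\lesssim I(\cP_{(sn,tn]}|\cF_n\vee Z_n)\lesssim(t-s)n\,h^+(\lambda).\]
The same holds for $T^{-1}$ and $h^-$.
\end{prop}
\begin{proof}
For any $J$ and for $n$ large, $\cF_n\vee Z_n\subset T^{-\lfloor sn\rfloor}\cG^+_{\lambda_1,J}$, because $\lambda_1(\lfloor sn\rfloor-k)\ge n$. Rule (c) gives the lower bound.

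For the upper bound, fix $\eps>0$ and $\gamma\in(0,\frac12)$. Take $r$ large and $\theta,\Gamma$ as in Lemma~\ref{lemprop}. By \eqref{grid}, the measure of
\[N_J=\big\{x:\ \dist(f(T^{-i}x),\partial\cD_{\lambda i})\le2\Gamma(x)e^{-\theta i}\text{ for some }i\ge J\big\}\]
tends to $0$. Choose $J$ with $\int_{N_J}(I(\cP_1)-\log\gamma)\,d\mu<\gamma$. By martingale convergence, there is $J'\ge J$ such that the countable partition
\[\mathcal Q=\cP_{[-J',0]}\vee\bigvee_{J\le i\le J'}(f\circ T^{-i})^{-1}\cD_{\lambda i}\]
satisfies $H(\cP_1|\mathcal Q)\le h^+(\lambda)+\gamma$.

Fix a regular set $E$. For $\lfloor sn\rfloor\le j\le\lfloor tn\rfloor$, let $\zeta_j=\cP_{[0,j]}\vee Z_n\vee\cB_n$. Select a point $y$ in each atom of $\zeta_j$, with $y\in E$ if the atom meets $E$. On this atom, we predict $\cP_{j+1}$ by giving to $T^{-j-1}P$, $P\in\cP$, the weight
\[q_j=(1-\gamma)\,\mu\big(T^{-1}P\,\big|\,\mathcal Q(T^jy)\big)+\gamma\,\mu(P).\]
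The first term is omitted if $\mathcal Q(T^jy)$ is null.

Let $x\in E$ be typical and $n$ large, so that in particular $\lfloor sn\rfloor\ge J'$ and $1/n\le e^{-\theta J'}$. If $T^jx\notin N_J$, Lemma~\ref{lemprop} shows that $f(T^{j-i}y)$ and $f(T^{j-i}x)$ are in the same cube of $\cD_{\lambda i}$ for $J\le i\le J'$. Hence $\mathcal Q(T^jy)=\mathcal Q(T^jx)$. In all cases, the weight of the true symbol satisfies $-\log q_j\le\psi(T^jx)$, where
\[\psi=I(\cP_1|\mathcal Q)-\log(1-\gamma)+1_{N_J}\big(I(\cP_1)-\log\gamma\big).\]
We have $\int\psi\,d\mu\le h^+(\lambda)+4\gamma$. Lemma~\ref{lempred} and Birkhoff's theorem give
\[I(\cP_{(sn,tn]}|\zeta_{\lfloor sn\rfloor})\lesssim(t-s)n\,(h^+(\lambda)+4\gamma)\]
on $E$, hence on $X_k$. By the chain rule and (b), removing $\cB_n$ from the condition costs at most $2\eps n\dim M+o(n)$. We let $\gamma$ and $\eps$ go to $0$ and use (a). The proof for $T^{-1}$ is identical.
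\end{proof}

For an integer $b\ge1$, let $W_n=\cP_{[-bn,bn]}$ and consider the mutual information
\[\Theta_n=I(W_n)-I(W_n|Z_n)=I(Z_n)-I(Z_n|W_n).\]

\begin{prop}\label{propmutual}
We have $h^\pm(\lambda)=h$ for all small $\lambda>0$. If $b$ is large enough, then $\Theta_n\approx Dn$ on $X_k$, where $D$ is given by \eqref{LYformula}.
\end{prop}
\begin{proof}
The functions $h^\pm$ do not depend on $k$, so we may assume $\mu(X_k)>0$. Suppose that $\lambda_0>0$ is not an observed exponent. Choose
\[1/t<1/s<\lambda_1<\lambda_0<\lambda\]
so close together that $\lambda$ is admissible for $t$. Proposition~\ref{propblock} gives $h^+(\lambda_1)\le h^+(\lambda)$. By monotonicity, $h^+$ is constant near $\lambda_0$. Thus $h^+$ is a step function which can jump only at the positive observed exponents. Likewise $h^-$ can jump only at the moduli of the negative ones.

Up to $I(\cP_0|Z_n)\approx0$, the chain rule writes $I(W_n|Z_n)$ as
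\[I(\cP_{[-bn,0)}|\cP_0\vee Z_n)+I(\cP_{(0,bn]}|\cP_{[-bn,0]}\vee Z_n).\]
Cut $(0,b]$ into short intervals $(s,t]$, expand both terms accordingly, and apply Proposition~\ref{propblock} to each piece. The first interval $(0,t]$ contributes at most $tnh+o(n)$, by (a) and (d). As the mesh goes to $0$, the lower and upper bounds are Riemann sums of the same monotone functions. Together with (d), this gives
\[\Theta_n\approx n\int_0^b\big(2h-h^+(1/s)-h^-(1/s)\big)\,ds\qquad\text{on }X_k.\]
By (b), $\Theta_n\le I(Z_n)\lesssim Nkn$. The integral is therefore bounded as $b\to\infty$, which forces $h^\pm=h$ near $0$. The integrand then equals $\sum_{0<|\chi|<1/s}h_\chi$ for all but finitely many $s$. So the integral is $D$ as soon as $b\ge1/|\chi|$ for every nonzero observed exponent $\chi$.
\end{proof}

\subsection{Majoration of the remaining information}
\begin{prop}\label{proprest}
Let $\eps>0$. If $b$ is large enough, then for every $k\ge1$
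\[I(Z_n|W_n)\lesssim(\kappa+2\eps\dim M)\,n.\]
\end{prop}
\begin{proof}
The left side increases with $k$, and the $X_k$ increase to a set of full measure. It is thus enough to work on $X_k$. Take $r\ge2/\eps$, then $\theta\in(0,\sigma]$ smaller than the modulus of every nonzero exponent of $A$, and $b\ge2/\theta$.

Let $E$ be regular, $x\in E$ typical, $n$ large and $y\in E\cap(W_n\vee\cB_n)(x)$. By \eqref{errors} and \eqref{fast} with $m=0$ and $j=bn$, the component of $\Delta_0=\delta_x(y)$ along the positive exponents is at most $e^{-2n+o(n)}$. Using $T^{-1}$, the same holds for the negative exponents. Let $w$ be given by Lemma~\ref{lemfirst}, and let $w^0$ be its component in the Oseledets space $E^0_x$ of $dT$ for the exponent $0$. Projecting the formula of that lemma on the exponent $0$, we obtain
\[\Delta_0=\iota w^0+O_x(|w|^2+e^{-n}).\]
By \eqref{taylor}, the vector $u=F(y)-F(x)$ therefore satisfies
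\[\dist\big(u,d_xF(E^0_x)\big)=O_x(|u|^2+e^{-n}).\]
The space $d_xF(E^0_x)$ has dimension $\kappa$. After splitting $E$ into finitely many parts, we may suppose that one coordinate projection $\pi:\R^{Nk}\to\R^\kappa$ is injective on it for all $x\in E$. Since $|u|=O(e^{-2\eps n})$, the quadratic term can be absorbed, and
\[|u|=O_x(|\pi u|+e^{-n}).\]

Let $Y_n$ be the partition recording $\pi F$ up to $e^{-n}$, which has $O(e^{\kappa n})$ atoms. Select a point $y\in E$ in each atom of $W_n\vee\cB_n\vee Y_n$ which meets $E$. For almost every $x\in E$ and all large $n$, the point selected in the atom of $x$ satisfies $|F(y)-F(x)|\le ne^{-n}$. This leaves $O(n^{Nk})$ possibilities for $Z_n(x)$. By (b), $I(Z_n|W_n\vee\cB_n\vee Y_n)\approx0$ on $E$, and $I(\cB_n\vee Y_n|W_n)\lesssim(\kappa+2\eps\dim M)n$. The chain rule concludes.
\end{proof}

Since $I(Z_n)=\Theta_n+I(Z_n|W_n)$ and $\eps$ is arbitrary, the last two propositions and (e) give
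\begin{equation}\label{dimbounds}
D\le\underline d^F_\mu\le\overline d^F_\mu\le D+\kappa\qquad\text{almost everywhere on }X_k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thflow}]
By \eqref{dimbounds} we may assume $\kappa=1$. The derivative of $F$ along the flow is then nonzero almost everywhere on $X_k$. It suffices to prove $I(Z_n|W_n)\gtrsim n$ there, for each $b$.

Let $\gamma\in(0,\frac12)$. Choose one compact subset in each of finitely many atoms of $\cP$, so that their union $G$ satisfies $\int_{M\setminus G}(I(\cP)-\log\gamma)\,d\mu<\gamma$. Choose $\rho>0$ so that orbit segments of duration $\rho$ have diameter less than half the distance between any two of these compact sets. Let $U$ be a flow box of duration at most $\rho$, in which some component of $F$ has its derivative along the flow bounded away from $0$. Countably many such boxes cover $X_k$ up to a null set.

Let $\pi$ be the projection of $U$ to its base along the orbits, extended by the identity outside $U$. Let $\cF$ be the $\sigma$-algebra generated by $U$ and $\pi$. In $U$ the conditional measures are uniform on orbit segments, so $I(Z_n|\cF)\ge n-O(1)$ on $U$.

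If $T^jx\in G$, the compact set nearest to $T^j\pi x$ is the one containing $T^jx$. We predict $\cP_j$ by giving the weight $1-\gamma$ to this guess and adding $\gamma\mu$. Lemma~\ref{lempred} and Birkhoff's theorem give $I(W_n|\cF)\lesssim6b\gamma n$. Hence, on $U$,
\[I(Z_n|W_n)\gtrsim I(Z_n|W_n\vee\cF)\ge I(Z_n|\cF)-I(W_n|\cF)\gtrsim(1-6b\gamma)n.\]
We let $\gamma$ go to $0$.
\end{proof}

\section{Recurrence rate and dimension without mixing}\label{recurrence}
An early return would give a short description of $Z_n$ in terms of the remote future. This idea comes from the work of Ornstein and Weiss \cite{OW} and Kontoyiannis \cite{Ko} on the repetition of words.

\begin{lem}\label{lemreturn}
For all $k$ and $b$, almost everywhere on $\{\liminf\Theta_n/n>0\}$,
\[\underline R^F\ge\liminf\Theta_n/n\qquad\text{and}\qquad\overline R^F\ge\limsup\Theta_n/n.\]
\end{lem}
\begin{proof}
Let $\gamma>0$. By Proposition~\ref{propmutual}, there are $\lambda$ and $J$ with $H(\cP_{-1}|\cG^-_{\lambda,J})\ge h-\gamma/(4b)$. Put $\cS_n=T^{-bn}\cG^-_{\lambda,J}$. Rule (c) for $T^{-1}$ and rule (d) give $I(W_n|\cS_n)\gtrsim I(W_n)-\gamma n/2$. By the chain rule and (a),
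\begin{equation}\label{future}
I(Z_n|\cS_n)\ge I(W_n|\cS_n)-I(W_n|\cS_n\vee Z_n)\gtrsim\Theta_n-\gamma n/2.
\end{equation}

Let $a=b+1/\lambda$. For $n$ large and every $m\ge an$, the partition $T^{-m}Z_n$ is $\cS_n$-measurable. We define a predictor for $Z_n$ by spreading, for each $m\ge an$, the weight $1/(m\log^2m)$ equally over the cube of $F(T^mx)$ and its $3^{Nk}-1$ neighbors. By Lemma~\ref{lempred}, for almost every $x$ and all large $n$, any $m\ge an$ with $|F(T^mx)-F(x)|<e^{-n}$ satisfies
\[I(Z_n|\cS_n)(x)\le\log m+2\log\log m+O(\log n).\]
We compare this with \eqref{future} and recall that $\Theta_n\lesssim Nkn$. For almost every $x$ and all large $n$, we get
\begin{equation}\label{noreturn}
|F(T^mx)-F(x)|\ge e^{-n}\qquad\text{whenever }an\le m\le e^{\Theta_n(x)-\gamma n}.
\end{equation}

Suppose now that $\liminf\Theta_n(x)/n>2\gamma$. For all $m$ larger than some $p_0$, we may apply \eqref{noreturn} with $n=\lceil\gamma^{-1}\log m\rceil$, which gives $|F(T^mx)-F(x)|\ge e^{-1}m^{-1/\gamma}$. So for $n$ large there is no return within $e^{-n}$ at a time $p_0<m\le an$ either. Thus $\log\tau^F_{e^{-n},p}(x)\ge\Theta_n(x)-\gamma n$ for $p\ge p_0$ and $n$ large. We let $\gamma$ go to $0$.
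\end{proof}

\begin{proof}[Proof of Theorems~\ref{thgen} and~\ref{thmain}]
The jumps of each of $h^+$ and $h^-$ add up to at most $h\le h_\mu(T)$. If $D>0$, Proposition~\ref{propmutual} and Lemma~\ref{lemreturn} give $\underline R^F\ge D$ on $X_k$. If $D=0$, this bound is trivial. The other inequalities of Theorem~\ref{thgen} are \eqref{RSineq} and \eqref{dimbounds}. When $\kappa=0$ they force the four quantities to equal $D$, which is Theorem~\ref{thmain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proprec}]
Take $k=1$. For each $\eps>0$, Proposition~\ref{proprest} provides $b$ with $\Theta_n\gtrsim I(Z_n)-2\eps n\dim M$. We apply Lemma~\ref{lemreturn} and (e), and let $\eps$ go to $0$. This gives $\underline R^f\ge\underline d^f_\mu$ and $\overline R^f\ge\overline d^f_\mu$ almost everywhere on $\{\underline d^f_\mu>0\}$. The reverse inequalities are \eqref{RSineq}.
\end{proof}

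\end{document}
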